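\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Jacobians in the powers of a fixed abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

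\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over an algebraically closed field of any characteristic. We prove that only finitely many curves of genus at least $2$, all genera taken together, have a Jacobian isomorphic to an abelian subvariety of a power of $A$. For a supersingular elliptic curve this is Ekedahl's theorem on superspecial curves. We also bound the genus of the curves over a finitely generated field whose Jacobian is a separable quotient of a power of a given abelian variety, which extends a theorem of Serre from finite fields. In characteristic zero this answers the boundedness question of Ekedahl and Serre when the ground field and the isogeny factors are prescribed. Their question in its unrestricted form remains open.
\end{abstract}

\maketitle

\section{Introduction}

How far can the Jacobian of a curve of large genus decompose? Ekedahl and Serre \cite{ES} asked whether the genus of a complex curve is bounded when its Jacobian is isogenous to a product of elliptic curves. They gave an example of genus $1297$, and Auffarth \cite{Au} has recently found one of genus $1777$. No upper bound is known.

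Bounds have been obtained in several situations where the factors are under control.
\begin{enumerate}
\item Ekedahl \cite{Ek} showed that in characteristic $p$ a curve whose Jacobian is isomorphic to a power of a supersingular elliptic curve has genus at most $p(p-1)/2$.
\item Over a fixed finite field, the genus is bounded as soon as the simple isogeny factors of the Jacobian lie in a given finite set. Serre \cite{Se1} deduced this from the work of Tsfasman and Vl\u adu\c t \cite{TV} on the limit distribution of Frobenius angles. Elkies, Howe and Ritzenthaler \cite{EHR} made the bound explicit.
\item Kukulies \cite{Ku} treated families of complex curves whose Jacobian is isogenous to a power of a modular family of elliptic curves, and Lu and Zuo \cite{LZ} obtained the bound $g\leq 11$ for the corresponding Shimura curves. Chen, Lu and Zuo \cite{CLZ} bounded the genus over number fields for powers of an elliptic curve which has complex multiplication or satisfies the Sato--Tate conjecture.
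\end{enumerate}

Over infinite fields these results concern elliptic factors, and each relies on some special property of them. Our aim is to treat an arbitrary abelian variety $A$ in arbitrary characteristic. We prove two statements.

The first is geometric (theorem \ref{main1}): \emph{over an algebraically closed field, only finitely many curves of genus at least $2$ have a Jacobian which embeds in a power of $A$.} No compatibility with polarizations is required. In particular, only finitely many such Jacobians are isomorphic to products of varieties taken from a given finite list.

The second is arithmetic (theorem \ref{main2}): \emph{over a finitely generated field $K$, the curves $C$ for which there is a separable surjective $K$-homomorphism $A^n\to\Jac(C)$ have bounded genus.} In characteristic zero the condition only says that each simple isogeny factor of $\Jac(C)$ is an isogeny factor of $A$. No equidistribution conjecture is assumed. Neither statement settles the original question of Ekedahl and Serre, in which both the factors and the field of definition are allowed to vary.

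The idea of comparing the height of a curve with its reducible fibres over small finite fields comes from \cite{Ku} and \cite{CLZ}. We add three ingredients. The first is a lower bound for the distance between two components of a fibre, which needs only a field of definition of the Jacobian. The second is the use of Zhang's admissible pairing \cite{Zh1}, thanks to which a fibre contributes to the height a fixed positive multiple of the genus as soon as none of its components carries more than half of the genus. This makes information on the distribution of Frobenius angles unnecessary. The third is an induction on the transcendence degree.

The paper is arranged as follows. In section \ref{sectheights} we show that the heights of the relevant abelian varieties grow at most linearly with the dimension. Section \ref{sectineq} contains the estimate for distances and the resulting inequality between the height and the reductions of a Jacobian. The genus bounds are proved in section \ref{sectbounds}. Each of these sections ends with examples. Section \ref{sectquestions} lists what remains open.

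\section{Abelian varieties and their heights}
\label{sectheights}

\subsection{Definitions and basic properties}

Curves over a field are smooth, projective and geometrically connected. An embedding of abelian varieties is a homomorphism which is a closed immersion. We write $A^\vee$ for the dual of $A$.

\begin{definition}
Let $A$ and $B$ be abelian varieties over a field $K$.
\begin{enumerate}
\item $B$ is dominated by $A$ if there is a surjective $K$-homomorphism $A^n\to B$ for some $n$. It is separably dominated by $A$ if this homomorphism can be chosen separable, that is, smooth.
\item $K$ splits $A$ if every endomorphism of $A_{\bar K}$ is defined over $K$.
\item A geometric Jacobian over $K$ is a principally polarized abelian variety over $K$ which becomes isomorphic over $\bar K$ to the polarized Jacobian of a curve.
\end{enumerate}
\end{definition}

By Poincar\'e's reducibility theorem, $B$ is dominated by $A$ if and only if it is $K$-isogenous to an abelian subvariety of a power of $A$. Suppose that this holds and that $A$ has good reduction at a discrete valuation $v$. Then so has $B$, by the criterion of N\'eron--Ogg--Shafarevich \cite[\S 7.4]{BLR}, and the reduction $B_v$ is dominated by $A_v$.

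\begin{lemma}
\label{descent}
Let $\Omega$ be an algebraically closed field containing $K$.
\begin{enumerate}
\item Suppose that $K$ splits $A$ and that $B$ is dominated by $A$. Then every abelian subvariety of $B_\Omega$ is defined over $K$, together with all its polarizations, and is dominated by $A$.
\item A principally polarized abelian variety over $K$ which becomes a polarized Jacobian over $\Omega$ is a geometric Jacobian.
\item An abelian subvariety $J\subset A^n$ which has a principal polarization over $K$ is separably dominated by $A^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B_1$ and $B_2$ be dominated by $A$. By Chow's theorem all homomorphisms $B_{1,\Omega}\to B_{2,\Omega}$ are defined over the separable closure of $K$. They form a torsion-free group, which embeds Galois-equivariantly in $\End(A^n_{\bar K})\otimes\QQ$ for some $n$. Hence they are defined over $K$. Now an abelian subvariety $B'$ of $B_\Omega$ is the image of an endomorphism, and a polarization of $B'$ is a homomorphism to the isogenous variety $B'^\vee$.

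(2) Spread out the curve and the isomorphism over a finitely generated $\bar K$-algebra and specialize at a $\bar K$-point.

(3) Dualizing the exact sequence $0\to J\to A^n\to A^n/J\to 0$, we get a surjection $(A^\vee)^n\to J^\vee\simeq J$ whose kernel is an abelian variety.
\end{proof}

\subsection{Heights}

By a \emph{function field} we mean the function field of a curve over an algebraically closed field, of any characteristic. Let $K$ be a number field or a function field. A \emph{place} of $K$ is a nonzero prime ideal of the ring of integers in the first case and a closed point of the curve in the second. We put $n_v=\log \mathrm{N}v$ in the first case and $n_v=1$ in the second. For a finite extension $L/K$ with ramification indices $e_w$ we have
\begin{equation}
\label{degrees}
\sum_{w\mid v}e_wn_w=[L:K]\,n_v.
\end{equation}

Let $B$ be an abelian variety of dimension $g$ over $\bar K$. Choose a finite extension $L/K$ over which $B$ is defined and semistable. Let $\omega_B$ be the rank $g$ bundle of invariant differentials of its N\'eron model. If $K$ is a function field, we set
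$$h_K(B)=\frac{\deg\omega_B}{[L:K]}.$$
If $K$ is a number field, let $h_F(B)$ be the stable Faltings height for the metrics $\|\alpha\|^2=2^{-g}\left|\int\alpha\wedge\bar\alpha\right|$ on $\det\omega_B$, and set
$$h_K(B)=[K:\QQ]\left(h_F(B)+\frac g2\log(2\pi^2)\right).$$
In both cases $h_K$ does not depend on $L$, is additive on products, and satisfies $h_L=[L:K]\,h_K$.

\begin{proposition}
\label{linear}
Let $A$ be an abelian variety over $K$. There is a constant $c>0$ such that $h_K(B)\leq c\dim B$ in each of the following cases:
\begin{enumerate}
\item $K$ is a function field and $B$ is separably dominated by $A$;
\item $K$ is a number field and $B$ is an abelian subvariety of a power of $A_{\bar K}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Here we take $\omega_A$ and $\omega_B$ for the N\'eron models over $K$ itself. Comparing the base change of the N\'eron model of $B$ with the N\'eron model over $L$ gives $h_K(B)\leq\deg\omega_B$. Fix a line bundle $M$ of positive degree and an injection of sheaves $\omega_A\to M^{\oplus r}$. A smooth surjection $A^n\to B$ extends to the N\'eron models and induces an injection $\omega_B\to\omega_A^{\oplus n}\to M^{\oplus rn}$. Taking the $g$-th exterior power, where $g=\dim B$, we find a nonzero map $\det\omega_B\to M^{\otimes g}$. Thus $\deg\omega_B\leq g\deg M$.

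(2) We work over $\bar K$. Fix an isogeny $f$ from $A$ to a product of powers of pairwise non-isogenous simple varieties $A_1,\dots,A_s$, each having a maximal order as its ring of endomorphisms. To obtain such an $A_i$, multiply the period lattice of a simple factor by a maximal order containing its endomorphism ring. Let $N$ be an integer killing $\ker f$.

For $B\subset A^n$ let $B'$ be its image under $f^n$. The isogeny $B\to B'$ has degree at most $N^{2\dim B}$. An isogeny of degree $m$ changes $h_F$ by at most $\frac12\log m$ (see \cite{Fa1}), so
$$h_F(B)\leq h_F(B')+\dim B\cdot\log N.$$
The variety $B'$ is the product of its isotypic parts. It is therefore enough to show that every abelian subvariety $B''\subset A_i^m$ is a product of varieties taken from a finite list which does not depend on $m$.

Put $R=\End(A_i)$ and $P=\Hom(A_i,B'')\subset R^m$. The right $R$-module $R^m/P$ is torsion-free, hence projective, since $R$ is a maximal order. So $P$ is a direct summand of $R^m$, and it is a direct sum of modules $P_j$ of rank one. These are the images of orthogonal idempotents $e_j\in M_m(R)=\End(A_i^m)$. As $B''$ is generated by the images of the elements of $P$, we have $B''=\prod_je_j(A_i^m)$. The isomorphism class of $e_j(A_i^m)$ depends only on that of $P_j$, and by the Jordan--Zassenhaus theorem there are finitely many of the latter.
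\end{proof}

\subsection{Specialization in positive characteristic}

In residue characteristic $p$ an embedding of abelian varieties can acquire a kernel upon reduction \cite[\S 7.5]{BLR}. For this reason our induction in characteristic $p$ will keep track of heights instead of embeddings.

Let $\Omega_0\subset\Omega_1\subset\cdots$ be algebraic closures of the fields $F_t=\FF_p(T_1,\dots,T_t)$, $t\geq0$. For $1\leq i\leq t$ let $k_i\subset\Omega_t$ be the algebraic closure of the field generated by the $T_j$ with $j\leq t$, $j\neq i$. Then $\Omega_t$ is an algebraic closure of the function field $k_i(T_i)$. For an abelian variety $B$ over $\Omega_t$ we write $h_i(B)=h_{k_i(T_i)}(B)$.

We also write $h_i$ for the absolute Weil height on $\PP^M(\Omega_t)$ relative to $k_i(T_i)$. The height of a nonzero polynomial is that of its vector of coefficients. These heights are non-negative. All places being non-archimedean, Gauss's lemma shows that the height of a product of polynomials is the sum of their heights.

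We recall a property of the minimal compactification of the moduli space of principally polarized abelian varieties of dimension $g$ \cite[Chap.~V, \S 2]{FC}. It has a projective embedding such that, for some $w\geq1$, the pull-back of $\cO(1)$ by the moduli map of any semistable family over a curve is $(\det\omega_B)^{\otimes w}$. So the moduli point $x$ of a principally polarized $B$ over $\Omega_t$ satisfies
\begin{equation}
\label{moduli}
h_i(x)=w\,h_i(B).
\end{equation}
In particular $h_i(B)\geq0$.

\begin{proposition}
\label{special}
Let $K\subset\Omega_t$ be an extension of $F_t$ of finite degree $D$, and let $a\in\Omega_0$. Let $v$ be an extension to $\Omega_t$ of the $(T_t-a)$-adic valuation of $\Omega_{t-1}(T_t)$, so that its residue field is $\Omega_{t-1}$. If a principally polarized abelian variety $B$ over $K$ has good reduction at $v|_K$, then
$$h_i(B_v)\leq D\,h_i(B)\qquad(1\leq i<t).$$
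\end{proposition}

\begin{proof}
Let $x=(x_0:\dots:x_M)\in\PP^M(K)$ be the moduli point of $B$. Its reduction $\bar x$ is the moduli point of $B_v$. Take the norm from $K$ to $F_t$ of the linear form $\sum x_jU_j$. Multiply it by an element of $F_t^*$ so as to get a polynomial $\Phi(U)$ whose coefficients lie in $\FF_p[T_1,\dots,T_t]$ and have no common factor. Over $\Omega_t$ it is a constant times a product of $D$ conjugates of our linear form, and each of these has height $h_i(x)$. Hence
$$\deg_{T_i}\Phi=h_i(\Phi)=D\,h_i(x).$$

The polynomial $\bar\Phi$ obtained by putting $T_t=a$ is not zero, for otherwise the minimal polynomial of $a$ would divide every coefficient of $\Phi$. Normalizing the linear factors of $\Phi$ at $v$ and reducing them, we see that $\sum\bar x_jU_j$ divides $\bar\Phi$ over $\Omega_{t-1}$. Therefore
$$h_i(\bar x)\leq h_i(\bar\Phi)\leq\deg_{T_i}\bar\Phi\leq\deg_{T_i}\Phi=D\,h_i(x).$$
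It remains to apply (\ref{moduli}).
\end{proof}

\subsection{Examples}

\begin{example}[Frobenius twists]
\label{twists}
Let $E$ be a non-isotrivial elliptic curve over a function field $K$ of characteristic $p$. Its Frobenius twists $E^{(p^r)}$ are dominated by $E$ and have height $p^rh_K(E)$. So separability cannot be omitted from proposition \ref{linear}.
\end{example}

\begin{example}[Complex multiplication]
\label{CM}
Let $R$ be an order in a CM field, and fix a CM type. It defines a complex structure on $R\otimes\RR$. For each nonzero $R$-lattice $\Lambda$ we get an abelian variety $A_\Lambda=(\Lambda\otimes\RR)/\Lambda$. A surjection $R^n\to\Lambda$ gives a surjection $A_R^n\to A_\Lambda$ with connected kernel. Thus every $A_\Lambda$ which admits a principal polarization embeds in a power of $A_R^\vee$.
\end{example}

\section{The height inequality}
\label{sectineq}

\subsection{Distances in a fibre of compact type}

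Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$ and algebraically closed residue field $k$. Let $X$ be a regular semistable model over $O$ of a curve whose Jacobian has good reduction. The components of the special fibre $X_k$ are then smooth and its dual graph is a tree, in which we give length $1$ to each edge. The scheme $\cJ=\Pic^0_{X/O}$ is an abelian scheme, and $\cJ_k$ is the product of the polarized Jacobians of the components \cite[Chap.~9]{BLR}.

\begin{proposition}
\label{distance}
Let $m\geq1$. Suppose that $O_m=O/\varpi^m$ contains $k$ as a coefficient field, and that there is an isomorphism $\cJ\otimes_OO_m\simeq\cJ_k\otimes_kO_m$ lifting the identity. Then any two distinct components of $X_k$ of positive genus are at distance at least $m$.
\end{proposition}

\begin{proof}
A section of $X$ defines an Abel--Jacobi map on the generic fibre, and this map extends to a morphism $X\to\cJ$. Indeed, it extends after a sequence of blow-ups of closed points of the regular surface $X$, and the exceptional curves are contracted because $\cJ_k$ contains no rational curve. The images of two sections $P,Q$ meeting the same component differ by the class of $\cO_X(P-Q)$. Hence on each component of $X_k$ the morphism is a translate of the Abel--Jacobi map into the corresponding factor of $\cJ_k$.

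Let $C_0,C_1,\dots,C_d$ be the successive components along a simple path in the tree, where $C_0$ has positive genus and $1\leq d\leq m-1$. We must show that $C_d$ is rational. The hypothesis gives a morphism of $k$-schemes
$$f\colon X\otimes_OO_m\to\cJ\otimes_OO_m\to\cJ_k\to\Jac(C_0).$$
It restricts to a closed immersion on $C_0$ and is constant on every other component of $X_k$.

Put $P_i=C_{i-1}\cap C_i$, and let $Y_i$ be the union of the components lying on the same side of $P_i$ as $C_i$. For $1\leq i\leq d$ we construct a section $u_i$ of $\cO_X/\varpi^{m-i+1}$ on a neighbourhood of $Y_i$ with the following property:
\begin{equation}
\label{property}
\text{$u_i \bmod \varpi$ vanishes on $Y_i$ and restricts to a uniformizer of $C_{i-1}$ at $P_i$.}
\end{equation}
The curve $Y_1$ is connected, so $f$ maps it to the point $f(P_1)$. We take for $u_1$ the pull-back of a function which is regular near $f(P_1)$ and induces a uniformizer of $C_0$ at $P_1$.

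Suppose that $u_i$ has been constructed. The set $Y_i\setminus\{P_i\}$ is open in $X_k$, and $u_i$ vanishes on it modulo $\varpi$. By flatness we can write $u_i=\varpi z$ there, where $z$ is a section of $\cO_X/\varpi^{m-i}$. Since $m-i\geq1$, the reduction $\bar z$ is a well-defined regular function on $Y_i\setminus\{P_i\}$.

The completed local ring of $X$ at $P_i$ is $O[[x,y]]/(xy-\varpi)$, where $x=0$ defines $C_i$ and $y=0$ defines $C_{i-1}$. By (\ref{property}), a lift of $u_i$ to this ring has the form $xb$ with $b$ a unit. So $z=b/y$, and $\bar z|_{C_i}$ has a simple pole at $P_i$. It has no other pole, and is therefore an isomorphism $C_i\to\PP^1$.

If $i=d$ we are done. Otherwise $\bar z$ is equal to a constant $\beta\in k$ on the connected reduced projective curve $Y_{i+1}$, and $u_{i+1}=z-\beta$ satisfies (\ref{property}).
\end{proof}

\subsection{The inequality for geometric Jacobians}

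Let $K$ be a number field or a function field, and let $J$ be a geometric Jacobian over $K$. For a place $v$ of good reduction, let $g_v(J)$ be the largest genus of a curve over the algebraic closure of the residue field whose polarized Jacobian is a direct factor of $J_v$ over that closure.

\begin{theorem}
\label{ineq}
If $g=\dim J\geq2$ and $\Sigma$ is a finite set of places of good reduction of $J$, then
$$\sum_{v\in\Sigma}n_v\bigl(g-g_v(J)\bigr)\leq6\,h_K(J).$$
\end{theorem}

\begin{proof}
Choose a finite extension $L/K$, not necessarily separable, over which $J$ is the polarized Jacobian of a curve with semistable reduction. Let $X$ be the minimal regular model of this curve. Denote by $\omega^2$ the self-intersection of its relative dualizing sheaf, in the sense of Arakelov if $L$ is a number field. Let $\delta_w$ be the number of nodes of the geometric fibre at a place $w$.

Over a function field, Noether's formula reads $12h_L(J)=\omega^2+\sum_wn_w\delta_w$. Over a number field, the formula of Faltings \cite{Fa2} and Moret-Bailly \cite{MB2} is
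$$12[L:\QQ]\,h_F(J)=\omega^2+\sum_wn_w\delta_w+\sum_{\sigma\colon L\to\CC}\bigl(\delta(X_\sigma)-4g\log2\pi\bigr),$$
where $\delta(X_\sigma)$ is Faltings' invariant. Wilms \cite[Corollary 1.2]{Wi} proved that $\delta(X_\sigma)>-2g\log(2\pi^4)$. Since $2\log(2\pi^4)+4\log2\pi=6\log(2\pi^2)$, we have in both cases
\begin{equation}
\label{noether}
12\,h_L(J)\geq\omega^2+\sum_wn_w\delta_w.
\end{equation}

Next we use the non-negativity of the admissible self-intersection of the dualizing sheaf (\cite[\S 5]{Zh1}; see also \cite{LSW} for function fields of arbitrary characteristic). It says that
\begin{equation}
\label{zhang}
\omega^2\geq\sum_wn_w\varepsilon_w,
\end{equation}
where $\varepsilon_w\geq0$ is the following invariant of the dual graph at $w$ \cite[\S 4.1]{Zh2}:
$$\varepsilon_w=\sum_{x}\bigl(2q_x-2+\operatorname{val}x\bigr)\int r(x,y)\,d\mu(y).$$
Here $x$ runs over the vertices, $q_x$ is the genus of the corresponding component, $\operatorname{val}x$ is the valence, $r$ is the effective resistance and $\mu$ is the admissible measure.

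Let $w$ lie above some $v\in\Sigma$. The graph is then a tree, $r$ is the distance, and $\mu$ gives mass $q_y/g$ to each vertex $y$. An edge which separates two parts of total genus $j$ and $g-j$ contributes to $\delta_w+\varepsilon_w$ the amount
$$1+\frac{(2j-1)(g-j)+(2(g-j)-1)j}{g}=\frac{4j(g-j)}{g}.$$
Summing over the edges, we get
$$\delta_w+\varepsilon_w=\frac4g\sum_{\{x,y\}}q_xq_y\,r(x,y),$$
the sum being taken over unordered pairs of distinct vertices.

Let $O$ be the completed strict henselization of the local ring at $w$. The abelian scheme $\Pic^0$ of $X$ over $O$ is the base change of the abelian scheme extending $J$ at $v$. The ring $O/\varpi^{e_w}$ is an algebra over the residue field $\kappa$ of $v$, so over this ring our abelian scheme is the base change of $J_v$. As $\kappa$ is perfect, Hensel's lemma extends the embedding of $\kappa$ in $O/\varpi^{e_w}$ to a coefficient field. Hence proposition \ref{distance} applies with $m=e_w$, and $r(x,y)\geq e_w$ whenever $x\neq y$ and $q_xq_y\neq0$.

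We have $\sum q_x=g$ and $q_x\leq g_v(J)$. It follows that
$$\delta_w+\varepsilon_w\geq\frac{2e_w}{g}\Bigl(g^2-\sum_xq_x^2\Bigr)\geq2e_w\bigl(g-g_v(J)\bigr).$$
We insert this in (\ref{noether}) and (\ref{zhang}), drop the other places, and use (\ref{degrees}). The result is
$$12[L:K]\,h_K(J)\geq2[L:K]\sum_{v\in\Sigma}n_v\bigl(g-g_v(J)\bigr).\qedhere$$
\end{proof}

\begin{corollary}
\label{half}
In the setting of theorem \ref{ineq}, suppose that $h_K(J)\leq cg$ and $\sum_{v\in\Sigma}n_v>12c$. Then $g<2g_v(J)$ for some $v\in\Sigma$.
\end{corollary}

\begin{proof}
Otherwise the left hand side in theorem \ref{ineq} would exceed $6cg$.
\end{proof}

\subsection{Examples}

\begin{example}[Genus two]
In odd characteristic $p$, the pencils of Moret-Bailly \cite{MB1} are families of curves of genus $2$ over $\PP^1$. They have height $p-1$, and $5p-5$ of their fibres are unions of two elliptic curves. So the constant $6$ in theorem \ref{ineq} cannot be replaced by a number smaller than $5$.
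\end{example}

\section{Bounds for the genus}
\label{sectbounds}

\subsection{Finite fields}

Both of our inductions start from the theorem of Serre mentioned in the introduction. We include a short proof of the version that we need. Much better bounds are given in \cite{EHR}.

\begin{proposition}
\label{finite}
Let $A$ be an abelian variety of dimension $d$ over $\FF_q$. A geometric Jacobian $J$ over $\FF_q$ which is dominated by $A$ has dimension at most $2q^{6^d/2}$.
\end{proposition}

\begin{proof}
We may assume that $g=\dim J\geq2$. By the precise form of the Torelli theorem \cite{Se2}, either $J$ or its quadratic twist is the Jacobian of a curve $C$ over $\FF_q$. The Frobenius eigenvalues of $C$ are $\sqrt q\,e^{\pm i\theta_j}$, $1\leq j\leq g$, where the angles $\theta_j\in[0,\pi]$ take at most $d$ distinct values. By the box principle there is an integer $1\leq r\leq6^d$ such that each $r\theta_j$ lies within $\pi/3$ of $2\pi\ZZ$. Then
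$$0\leq|C(\FF_{q^r})|=q^r+1-2q^{r/2}\sum_{j=1}^g\cos r\theta_j\leq q^r+1-gq^{r/2},$$
and so $g\leq2q^{r/2}$.
\end{proof}

\subsection{Positive characteristic}

\begin{theorem}
\label{charp}
Let $K\subset\Omega_t$ be a finite extension of $F_t=\FF_p(T_1,\dots,T_t)$, let $A$ be an abelian variety over $K$, and let $c>0$. The geometric Jacobians $J$ over $K$ which are dominated by $A$ and satisfy
$$h_i(J)\leq c\dim J\qquad(1\leq i\leq t)$$
have bounded dimension.
\end{theorem}

\begin{proof}
We argue by induction on $t$, the case $t=0$ being proposition \ref{finite}. Let $t\geq1$ and $D=[K:F_t]$. The compositum $K'=K\Omega_{t-1}$ is a function field over $\Omega_{t-1}$, of degree at most $D$ over $\Omega_{t-1}(T_t)$.

We first make some choices which do not depend on $J$. There is a nonzero $f\in\FF_p[T_1,\dots,T_t]$ such that $A$ extends to an abelian scheme over the integral closure of $\FF_p[T_1,\dots,T_t,1/f]$ in $K$. Infinitely many $a\in\Omega_0$ satisfy $f(T_1,\dots,T_{t-1},a)\neq0$. Fix a finite set $\Sigma$ of more than $12Dc$ places of $K'$, each lying over $T_t=a$ for such an $a$.

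For $v\in\Sigma$ the variety $A$ has good reduction at $v|_K$. The residue field of $v|_K$ is a finite extension of $F_{t-1}$ inside $\Omega_{t-1}$. Let $\kappa_v\subset\Omega_{t-1}$ be a finite extension of it which splits $A_v$. Let $G_v$ be the bound given by the induction hypothesis for the field $\kappa_v$, the variety $A_v$ and the constant $2Dc$.

Now let $J$ be as in the statement, of dimension $g\geq2$. We have $h_{K'}(J)\leq Dh_t(J)\leq Dcg$. By corollary \ref{half} there is a place $v\in\Sigma$ such that $J_v=J'\times J''$ as a principally polarized variety over $\Omega_{t-1}$, where $J'$ is the Jacobian of a curve of genus $g'>g/2$. By lemma \ref{descent}, $J'$ comes from a geometric Jacobian over $\kappa_v$ dominated by $A_v$. The heights of $J''$ are non-negative, so proposition \ref{special} gives
$$h_i(J')\leq h_i(J_v)\leq D\,h_i(J)\leq Dcg\leq2Dc\,g'\qquad(1\leq i<t).$$
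Hence $g'\leq G_v$, and $g<2\max_{v\in\Sigma}G_v$.
\end{proof}

\subsection{Characteristic zero}

\begin{theorem}
\label{char0}
Let $\Omega$ be an algebraically closed field of finite transcendence degree $t$ over $\QQ$, and let $A$ be an abelian variety over $\Omega$. The curves over $\Omega$ whose Jacobian embeds in a power of $A$ have bounded genus.
\end{theorem}

\begin{proof}
We use induction on $t$. Write $\Omega=\bar K$, where $K$ is a number field if $t=0$, and a function field over an algebraically closed field of transcendence degree $t-1$ if $t\geq1$. We choose $K$ so that $A$ is defined over $K$ and split by $K$.

By lemma \ref{descent}, every Jacobian embedded in $A_\Omega^n$ comes from a geometric Jacobian $J\subset A^n$ over $K$, which is separably dominated by $A^\vee$. By proposition \ref{linear} we have $h_K(J)\leq c\dim J$, with $c$ independent of $J$. Fix a finite set $\Sigma$ of places of good reduction of $A$ such that $\sum_{v\in\Sigma}n_v>12c$. In view of corollary \ref{half}, it suffices to bound $g_v(J)$ for each $v\in\Sigma$.

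Let $t=0$, and let $\kappa_v$ be a finite extension of the residue field which splits $A_v$. By lemma \ref{descent}, the principally polarized factors of $J_v$ over $\bar\kappa_v$ are defined over $\kappa_v$ and dominated by $A_v$. So proposition \ref{finite} bounds $g_v(J)$.

Let $t\geq1$. The residue field has characteristic zero, so reduction is bijective on geometric torsion points. Thus the homomorphism $J_v\to A_v^n$ is injective on torsion points, and in characteristic zero this makes it an embedding. Every factor of $J_v$ therefore embeds in $A_v^n$, and the induction hypothesis for $A_v$ bounds $g_v(J)$.
\end{proof}

\subsection{Main results}

\begin{theorem}
\label{main1}
Let $A$ be an abelian variety over an algebraically closed field $\Omega$. Up to isomorphism, there are only finitely many curves of genus at least $2$ over $\Omega$ whose Jacobian is isomorphic to an abelian subvariety of a power of $A$.
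\end{theorem}

\begin{proof}
Choose a finitely generated subfield $K$ over which $A$ is defined and which splits $A$. By lemma \ref{descent}, the Jacobians in question come from geometric Jacobians $J\subset A^n$ over $K$, separably dominated by $A^\vee$. In characteristic zero their dimension is bounded by theorem \ref{char0} applied to $A_{\bar K}$. In characteristic $p$ we regard $K$ as a finite extension of some $F_t$. Proposition \ref{linear}, applied to $A^\vee$ over each of the function fields $Kk_i$, gives $h_i(J)\leq c\dim J$ with $c$ independent of $J$. Then theorem \ref{charp} bounds the dimension.

It remains to prove finiteness for a given genus $g$. The group $\Hom(J,A)$ is free of rank at most $r=4g\dim A$. A set of $r$ generators defines a homomorphism $J\to A^r$ through which the embedding $J\to A^n$ factors, so it is itself an embedding. The variety $A^r$ has finitely many abelian subvarieties up to isomorphism \cite{LOZ}. Each of them has finitely many principal polarizations up to automorphisms \cite{NN}. We conclude by the Torelli theorem.
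\end{proof}

To pass from embeddings to isogenies in characteristic zero we use the theorems of Faltings over a finitely generated field $K\supset\QQ$ (\cite{Fa1}, \cite{Fa3}). They say that the Galois modules $V_\ell(B)$ are semisimple, that $\Hom_K(B,B')\otimes\ZZ_\ell$ is the module of Galois-equivariant maps $T_\ell(B)\to T_\ell(B')$, and that each $K$-isogeny class contains finitely many $K$-isomorphism classes.

\begin{lemma}
\label{cogenerator}
Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic zero. There is an abelian variety $A'$ over $K$ such that every $B$ dominated by $A$ embeds in a power of $A'$.
\end{lemma}

\begin{proof}
Let $d=\dim A$. We take for $A'$ the product of a set of representatives of the isomorphism classes in the $K$-isogeny class of $A^{2d}$. A basis of $\Hom_K(B,A')$ gives a homomorphism from $B$ to a power of $A'$. It suffices to show that its kernel contains no point $b\in B(\bar K)$ of prime order $\ell$.

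Lift such a point to $\tilde b\in T_\ell(B)$, and choose a linear form $\lambda\colon T_\ell(B)\to\ZZ_\ell$ with $\lambda(\tilde b)=1$. Let $W$ be the quotient of $V_\ell(B)$ dual to the Galois submodule generated by $\lambda$. In a cyclic semisimple module the multiplicity of a simple module is at most its dimension. The simple constituents of $W$ occur in $V_\ell(A)$, so their multiplicities are at most $2d$. Hence $V_\ell(A^{2d})\simeq W\oplus W'$ for some Galois module $W'$.

Let $T$ be the image of $T_\ell(B)$ in $W$, and let $T'$ be a Galois-stable lattice in $W'$. Then $T\oplus T'$ is the Tate module of a variety $A''$ which is $K$-isogenous to $A^{2d}$. The form $\lambda$ factors through $T$, so the image of $\tilde b$ in $T_\ell(A'')$ is not divisible by $\ell$. The map $T_\ell(B)\to T_\ell(A'')$ is congruent modulo $\ell$ to a $K$-homomorphism $B\to A''$, and this homomorphism does not kill $b$. Since $A''$ is a factor of $A'$, the lemma follows.
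\end{proof}

\begin{theorem}
\label{main2}
Let $A$ be an abelian variety over a finitely generated field $K$. The curves over $K$ whose Jacobian is separably dominated by $A$ have bounded genus.
\end{theorem}

\begin{proof}
In characteristic zero, combine lemma \ref{cogenerator} with theorem \ref{char0}. In characteristic $p$, apply proposition \ref{linear} over the fields $Kk_i$ and then theorem \ref{charp}.
\end{proof}

We deduce a statement of Shafarevich type in which the genus is not fixed in advance.

\begin{corollary}
\label{shafarevich}
Let $S$ be an integral scheme, smooth and of finite type over $\ZZ$, with field of rational functions $K$, and let $d\geq1$. There are only finitely many curves of genus at least $2$ over $K$ whose Jacobian extends to an abelian scheme over $S$ and has all its $K$-simple factors of dimension at most $d$.
\end{corollary}

\begin{proof}
By \cite{Fa3}, only finitely many abelian varieties of a given dimension over $K$ have good reduction at all points of codimension one of $S$, and the same holds for principally polarized varieties. Let $A$ be the product of those of dimension at most $d$. Our Jacobians are dominated by $A$, so theorem \ref{main2} bounds the genus. For each genus we apply the same finiteness theorem and the Torelli theorem over $K$ \cite{Se2}.
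\end{proof}

\subsection{Examples}

\begin{example}[Products of given varieties]
Let $A_1,\dots,A_s$ be abelian varieties over an algebraically closed field. By theorem \ref{main1}, only finitely many of the products $A_1^{n_1}\times\dots\times A_s^{n_s}$ are isomorphic to Jacobians as unpolarized varieties. For a single supersingular elliptic curve we recover the qualitative form of the theorem of \cite{Ek}.
\end{example}

\begin{example}[Complex multiplication]
Fix an order in a CM field and a CM type. Among the varieties $A_\Lambda$ of example \ref{CM}, for lattices $\Lambda$ of all ranks together, only finitely many are Jacobians.
\end{example}

\begin{example}[Hermitian curves]
Over $\bar\FF_p$ the curve $y^q+y=x^{q+1}$, $q=p^r$, has genus $q(q-1)/2$, and its Jacobian is isogenous to a power of a fixed supersingular elliptic curve. So theorem \ref{main1} becomes false in positive characteristic if ``isomorphic'' is replaced by ``isogenous''.
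\end{example}

\section{Open questions}
\label{sectquestions}

The last example has no known analogue in characteristic zero.

\begin{question}
Given a complex abelian variety $A$, is the genus bounded for the curves whose Jacobian is isogenous over $\CC$ to a subvariety of a power of $A$?
\end{question}

Our argument does not reach this case, because neither the heights nor the fields of definition stay bounded in a geometric isogeny class.

\begin{question}
Does corollary \ref{shafarevich} hold without the assumption of good reduction?
\end{question}

For $d=1$ this is the question of Ekedahl and Serre for curves and isogenies defined over a fixed finitely generated field. It is open already over $\QQ$.

\begin{question}
Can separability be omitted from theorem \ref{main2}?
\end{question}

By theorem \ref{charp}, the ratio of the height to the genus would have to tend to infinity in any sequence of counterexamples. Example \ref{twists} shows that this cannot be excluded by looking at abelian varieties alone.

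\begin{thebibliography}{EHR}

\bibitem[Au]{Au} R. Auffarth, \emph{A completely decomposable modular Jacobian of dimension $1777$}, arXiv:2611.16963.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CLZ]{CLZ} K. Chen, X. Lu, K. Zuo, \emph{On a question of Ekedahl and Serre}, arXiv:1703.10377.

\bibitem[Ek]{Ek} T. Ekedahl, \emph{On supersingular curves and abelian varieties}, Math. Scand. \textbf{60} (1987), 151--178.

\bibitem[ES]{ES} T. Ekedahl, J.-P. Serre, \emph{Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{317} (1993), 509--513.

\bibitem[EHR]{EHR} N. D. Elkies, E. W. Howe, C. Ritzenthaler, \emph{Genus bounds for curves with fixed Frobenius eigenvalues}, Proc. Amer. Math. Soc. \textbf{142} (2014), 71--84.

\bibitem[Fa1]{Fa1} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

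\bibitem[Fa2]{Fa2} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984), 387--424.

\bibitem[Fa3]{Fa3} G. Faltings, \emph{Complements to Mordell}, Chap. VI in: G. Faltings, G. W\"ustholz et al., Rational points, Vieweg, 1984.

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ku]{Ku} S. Kukulies, \emph{On Shimura curves in the Schottky locus}, J. Algebraic Geom. \textbf{19} (2010), 371--397.

\bibitem[LOZ]{LOZ} H. W. Lenstra, F. Oort, Yu. G. Zarhin, \emph{Abelian subvarieties}, J. Algebra \textbf{180} (1996), 513--516.

\bibitem[LSW]{LSW} N. Looper, J. Silverman, R. Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv preprint, 2021.

\bibitem[LZ]{LZ} X. Lu, K. Zuo, \emph{The Oort conjecture on Shimura curves in the Torelli locus of curves}, arXiv:1405.4751.

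\bibitem[MB1]{MB1} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque \textbf{86} (1981), 109--140.

\bibitem[MB2]{MB2} L. Moret-Bailly, \emph{La formule de Noether pour les surfaces arithm\'etiques}, Invent. Math. \textbf{98} (1989), 491--498.

\bibitem[NN]{NN} M. S. Narasimhan, M. V. Nori, \emph{Polarisations on an abelian variety}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 125--128.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997), 75--102.

\bibitem[Se2]{Se2} J.-P. Serre, appendix to: K. Lauter, \emph{Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields}, J. Algebraic Geom. \textbf{10} (2001), 19--36.

\bibitem[TV]{TV} M. A. Tsfasman, S. G. Vl\u adu\c t, \emph{Asymptotic properties of zeta-functions}, J. Math. Sci. \textbf{84} (1997), 1445--1467.

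\bibitem[Wi]{Wi} R. Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. \textbf{209} (2017), 481--539.

\bibitem[Zh1]{Zh1} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993), 171--193.

\bibitem[Zh2]{Zh2} S. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. \textbf{179} (2010), 1--73.

\end{thebibliography}

\end{document}
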